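# Random matrix theory for CPA at finite $n$: Diffusion and extended states for randomly rotated disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $n$-orbital model of Neu and Speicher, in which every lattice site carries a randomly rotated copy of a fixed matrix, at finite $n$. In all dimensions $d\ge2$ and inside the band, we prove that the one- and two-particle Green's functions are given by CPA once $n$ exceeds a power of the logarithm of the volume. The errors are $n^{-1}$ and $n^{-1/2}$ up to logarithms, down to an energy resolution equal to the inverse number of sites. It follows that the bulk eigenvectors are extended, and that the conductivity of the infinite lattice keeps its CPA value for stretched-exponentially long times. The disorder need not be weak or Gaussian, and the binary alloy is included.

---

The coherent potential approximation (CPA) [1] predicts diffusion throughout the band of a disordered lattice. Since it ignores Anderson localization [2], one would like to know on which scales it can be trusted. Wegner's model with $n$ Gaussian orbitals per site [3,4] yields a special CPA solution as $n\to\infty$. Neu and Speicher [5] obtained CPA for arbitrary disorder by using randomly rotated matrices. Their limit $n\to\infty$ is taken at a fixed distance $\eta$ from the real axis. It therefore gives no information on long times or on eigenvectors at finite $n$.

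Much more is now known for disorder with independent entries. Delocalization and quantum diffusion hold for Gaussian blocks whose size is a power of the volume [6], and diffusion holds on polynomial time scales at weak disorder [7]. For two-dimensional band matrices the localization length has exponential lower bounds [8]. The weakly disordered Anderson model has extended states for $d\ge3$ [9,10]. For rotated matrices with a prescribed spectrum, the local laws that we know of treat a single rotation and have no spatial structure [11].

In this letter we prove the CPA formulas of [5] at finite $n$, for volumes and times up to $\exp(n^c)$. The proof builds on several known ideas:

- switching on the disorder along a stochastic flow [12];
- unitary Brownian motion [13] and integration by parts on $U(n)$ [14] for sums of rotated matrices;
- closing the estimates with operator and Hilbert–Schmidt norms of blocks [8];
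- following the inverse of the Laplacian given by the Ward identity, together with a fourth moment of the resolvent, as introduced in [9] and used in continuous time in [10].

We add two ingredients. One is a martingale that joins CPA to the true model for every disorder distribution. The other is an exact evolution equation for a non-symmetric Laplacian. Together they identify the diffusion constant.

Let us first fix the model. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge5$ and $N=L^d$. Let $A$ be its adjacency matrix, with symbol $v(p)=2\sum_j\cos p_j$. For a Hermitian $n\times n$ matrix $f$ and independent Haar unitaries $U_x$, put
$$H=A\otimes1+\bigoplus_{x\in\Lambda}U_xfU_x^*.\tag{1}$$
We write $X_{xy}$ for the $n\times n$ blocks of an operator and $\pi_x$ for the projection onto the site $x$. We set $\operatorname{tr}=n^{-1}\operatorname{Tr}$ and $|X|_2^2=\operatorname{tr}X^*X$, and $\|X\|$ is the operator norm. For $z=E+i\eta$ the one- and two-particle Green's functions are
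$$\mathbf G=(z-H)^{-1},\qquad P_{xy}=|\mathbf G_{xy}|_2^2 .$$

The CPA equations for $G$ and the self-energy $\Sigma$ read
$$G=\frac1N\sum_p\frac1{\zeta-v(p)}=\operatorname{tr}\frac1{\Omega-f},\qquad \zeta=z-\Sigma,\quad\Omega=\Sigma+\frac1G .\tag{2}$$
They have a unique solution with $\operatorname{Im}\zeta,\operatorname{Im}\Omega\ge\eta$, and $G$ is the Cauchy transform of the free convolution of the spectral distributions of $A$ and $f$ [15]. With $\mathbf G_c=(\zeta-A)^{-1}$, the CPA two-particle function $P_c$ has the Fourier transform [1,5]
$$\hat P_c(q)=\frac{\Pi(q)}{1-\nu\Pi(q)},\qquad \Pi(q)=\sum_x|\mathbf G_c(0,x)|^2e^{iqx},\qquad\nu=\frac{\operatorname{Im}\Sigma}{\operatorname{Im}G}.\tag{3}$$

The $x$-th row sum and the $x$-th column sum of $P$ both equal $-\eta^{-1}\operatorname{Im}\operatorname{tr}\mathbf G_{xx}$. The remaining information on $P$ is contained in the Laplacian
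$$(\Delta_P\varphi)_x=\sum_yP_{xy}(\varphi_x-\varphi_y).$$
Its CPA counterpart $\Delta_c$ has the symbol $\hat P_c(0)-\hat P_c(q)$, which is positive for $q\ne0$. We work inside the band, in the sense that for some fixed $c_0\in(0,1)$
$$\|f\|\le c_0^{-1},\qquad\operatorname{tr}f^2-(\operatorname{tr}f)^2\ge c_0,\qquad-\operatorname{Im}G\ge c_0,\qquad|G|\le c_0^{-1}.\tag{4}$$

**Theorem.** *Fix $d\ge2$, $c_0$ and $k>0$, and put $\ell=\log(nN)$. There is $n_0$ such that the following holds if $n\ge\max(n_0,\ell^{100})$, $N^{-1}\le\eta\le1$, and (4) is satisfied. With probability at least $1-(nN)^{-k}$,*
$$\max_x|\operatorname{tr}\mathbf G_{xx}-G|\le\frac{\ell^{37}}n,\qquad\max_{x,y}\|\mathbf G_{xy}\|\le\ell^7,\tag{5}$$
*and, on functions of mean zero,*
$$\big\|\Delta_c^{-1/2}\Delta_P\Delta_c^{-1/2}-1\big\|\le\frac{\ell^{26}}{\sqrt n}.\tag{6}$$

These statements hold for a single sample. Since (6) is a relative bound, it controls the diffusion pole of (3) at all wavelengths.

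A first consequence is that the eigenvectors are extended. Suppose that (4) holds at $E+i/N$ for all $E$ in an interval $I$. A normalized eigenvector $u=(u_x)$ whose eigenvalue is within $\eta$ of $E$ obeys $\|u_x\|^2\le2\eta\|\mathbf G_{xx}\|$. We apply (5) on a grid of spacing $\eta=1/N$. With probability at least $1-(nN)^{-k}$, every such $u$ with eigenvalue in $I$ then satisfies
$$\max_x\|u_x\|^2\le2\ell^7/N .\tag{7}$$

A second consequence concerns the infinite lattice $\mathbb Z^d$. Up to a universal factor, the Kubo–Greenwood conductivity at resolution $\eta$ and its CPA value are
$$\sigma_n=\eta^2\sum_xx_1^2\,\mathbb EP_{0x},\qquad\sigma_c=(\operatorname{Im}\zeta)^2\int\frac{d^dp}{(2\pi)^d}\frac{|\partial_1v(p)|^2}{|\zeta-v(p)|^4}.$$
For $\eta\to0$, $\sigma_c$ is the dc-conductivity found in [5]. If (4) holds on $\mathbb Z^d$, $n$ is large and $\exp(-n^{1/101})\le\eta\le1$, then
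$$|\mathbb E\operatorname{tr}\mathbf G_{00}-G|\le C\,\frac{\log^{37}(n/\eta)}n,\qquad\Big|\frac{\sigma_n}{\sigma_c}-1\Big|\le C\,\frac{\log^{26}(n/\eta)}{\sqrt n}.\tag{8}$$

To see this, take $L=\lceil(n/\eta)^5\rceil$. By the Combes–Thomas bound [16], $\mathbf G$ decays on the length $1/\eta$, so passing to the torus costs only $O(\eta^{-C}e^{-c\eta L})$. The same is true for $G$ and $\Sigma$. Indeed, up to an additive constant they are Cauchy transforms of measures on a fixed interval, and the moments of these measures are unchanged up to order $L-3$. Now average (5) and (6), using $\|\mathbf G\|\le1/\eta$ on the exceptional event, and test (6) with the plane wave $q=(2\pi/L)e_1$. Since $1-\nu\Pi(0)=\eta/\operatorname{Im}\zeta$, the symbols of $\mathbb E\Delta_P$ and $\Delta_c$, multiplied by $2\eta^2/|q|^2$, equal $\sigma_n$ and $\sigma_c$ up to $O(|q|^2\eta^{-4})$. As $\sigma_c\ge c$, this gives (8).

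Condition (4) is the usual bulk condition. If $f$ is bounded and its spectral distribution converges to a non-degenerate law, the stability theorem of [11] gives (4) for large $n$ and $L$ on compact subsets of the regular bulk of the limiting density. For an explicit case, take the symmetric binary alloy with eigenvalues $\pm u$ on $\mathbb Z^d$, at $E=0$. Then $\zeta=iy$ and $G=-ig(y)$ with $g(y)=(2\pi)^{-d}\int y\,(y^2+v^2)^{-1}d^dp$, and (2) becomes
$$(y-\eta)\big(\eta+1/g(y)-y\big)=u^2 .$$
The function $y/g(y)-y^2$ increases from $0$ to $2d$. For $0<u^2<2d$, therefore, $y$ stays in a compact subset of $(0,\infty)$, and (4) holds for all $\eta\le1$.

We now prove the theorem. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d,c_0,k$. "With high probability" means outside an event of probability $(nN)^{-k'}$, with $k'$ as large as needed. We put
$$\lambda=\ell^6,\qquad\varepsilon=\lambda^4/\sqrt n,\qquad\varepsilon_1=\lambda^4/n .$$

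We begin by bringing CPA into a form in which it replaces a random matrix by its mean. Let $\alpha=\operatorname{Im}\Omega-\eta$ and $\beta=-\operatorname{Im}\Sigma$. By (2) and (4), $\Omega$ and $\zeta$ are bounded. The Nevanlinna representations of the reciprocal Cauchy transforms give
$$\Sigma-\operatorname{tr}f=\int\frac{\rho_f(dt)}{\Omega-t},\qquad z-\Omega=\int\frac{\rho_A(dt)}{\zeta-t}.$$
Here the positive measures $\rho_f,\rho_A$ live on a bounded interval, and their masses are the variances of $f$ and $A$. Hence $\beta\gtrsim\alpha+\eta$ and $\alpha\gtrsim\beta+\eta$. Since $\alpha+\beta+\eta=\operatorname{Im}(1/G)\asymp1$, we get $\alpha,\beta\asymp1$. Define
$$h=\Omega-f,\qquad a=1-2i\alpha h^{-1},\qquad a_0=\operatorname{tr}a,\qquad b=a-a_0,\qquad V=1-2i\alpha(\Omega-z+A)^{-1}.$$
Then $V$ is unitary, $a$ is normal, and
$$1-a^*a=4\alpha\eta|h|^{-2},\qquad h^{-1}=G+\frac{ib}{2\alpha},\qquad T:=1-|a_0|^2=4\alpha|G|^2\operatorname{Im}\zeta\asymp1 .$$
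We use the same letters for the rotated blocks $b_x=U_xbU_x^*$, etc., and for their direct sums. From $V-a=-2i\alpha(\Omega-z+A)^{-1}(z-H)h^{-1}$, and from the same identity with $\Sigma$ in place of $f$, we obtain
$$\mathbf G=h^{-1}-2i\alpha h^{-1}(V-a)^{-1}h^{-1},\qquad\mathbf G_c=G-2i\alpha G^2\Gamma_0,\qquad\Gamma_0:=(V-a_0)^{-1}.\tag{9}$$

By (2), $\Gamma_0$ has zero diagonal. It is symmetric, and it decays exponentially because $\operatorname{Im}\zeta\asymp1$ [16]. Put
$$K_{xy}=|\Gamma_0(x,y)|^2,\qquad K'_{xy}=\Gamma_0(x,y)^2,\qquad\tau=\operatorname{tr}b^*b\le T,\qquad\tau'=\operatorname{tr}b^2 .$$
Unitarity of $V$ gives $T\Gamma_0^*\Gamma_0=1+a_0\Gamma_0+\bar a_0\Gamma_0^*$, so $\hat K(0)=1/T$. For neighbouring sites, $\mathbf G_c(x,y)=G(z-\Omega)/2d$ has modulus $\asymp1$. Thus
$$\gamma(q):=1/T-\hat K(q)\asymp|q|^2 .$$

We also need the stability bound
$$\|(1-\theta^2\tau'K')^{-1}\|_{\infty\to\infty}\lesssim1\qquad(0\le\theta\le1).\tag{10}$$
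To prove it, let
$$\xi_p=b\hat\Gamma_0(p)=t\,\frac{v(p)+\Omega-z}{\zeta-v(p)},\qquad t=\frac{f-\Sigma}{\Omega-f}.$$
The average of $|\xi_p|_2^2$ over $p$ is $\tau/T\le1$. Hence
$$1-\operatorname{Re}\tau'\hat K'(q)\ge\frac1{2N}\sum_p|\xi_p-\xi_{p+q}^*|_2^2 .$$
Multiply the difference by the bounded factor $(\zeta-v(p))(\bar\zeta-v(p+q))$. The result is $-(t-t^*)v(p)v(p+q)$ plus terms affine in $v(p)$ and $v(p+q)$. Its Fourier coefficient at $e^{2ip_1}$ has norm $|t-t^*|_2$. This is $\gtrsim1$ by (4), because
$$\operatorname{Im}t=-|h|^{-2}\big[(\operatorname{Im}\Omega+\beta)f+\operatorname{Im}(\Sigma\bar\Omega)\big].$$
So the symbol of $1-\theta^2\tau'K'$ is bounded away from zero. Its kernel decays exponentially, and the Combes–Thomas argument gives (10).

Next we interpolate between $a_0$ and $a$. Let $W_x$ be independent Hermitian Brownian motions with $dW_x\,X\,dW_x=(\operatorname{tr}X)\,d\theta$. Start from independent Haar matrices at $\theta_0=(nN)^{-30}$ and let
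$$dU_x=i\theta^{-1/2}dW_xU_x-(2\theta)^{-1}U_x\,d\theta,\qquad\theta_0\le\theta\le1 .$$
At each time the $U_x$ are independent and Haar distributed. Put
$$M=a_0+\theta b,\qquad\Gamma=(V-M)^{-1}.$$
By Itô's formula $M$ is a martingale, $dM=i\theta^{1/2}[dW,b]$, and
$$d\Gamma=\Gamma(dM+\mathcal I\,d\theta)\Gamma,\qquad\mathcal I_s=\theta\big[\operatorname{tr}(b^2\Gamma_{ss})+(\operatorname{tr}\Gamma_{ss})b^2-2\operatorname{tr}(b\Gamma_{ss})b\big],\tag{11}$$
where $b=b_s$. Moreover $\operatorname{tr}(X\,dM_sY\,dM_s^*)=B_s(X,Y)\,d\theta$ with
$$B_s(X,Y)=\theta\big[\operatorname{tr}X\operatorname{tr}b^*bY+\operatorname{tr}b^*bX\operatorname{tr}Y-\operatorname{tr}b^*X\operatorname{tr}bY-\operatorname{tr}bX\operatorname{tr}b^*Y\big].\tag{12}$$
For $Y\ge0$ we have $dM_sY\,dM_s^*\lesssim(\operatorname{tr}Y)\,d\theta$. The quadratic variation of $\sum_s\operatorname{tr}X_s\,dM_s$ grows at a rate $\lesssim n^{-2}\sum_s|X_s|_2^2$.

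We use the matrix Freedman inequality [17] in the following form. A continuous $m\times m$ martingale $Y$ starting at $0$ satisfies
$$\mathbb P\Big(\sup\|Y\|\ge t,\ \Big\|\int dY\,dY^*\Big\|\le v,\ \Big\|\int dY^*dY\Big\|\le v\Big)\le2m\,e^{-t^2/2v}.\tag{13}$$
The setting is invariant under taking adjoints of $V,M,\Gamma$. Every estimate for columns therefore also holds for rows.

Let $\kappa=1-M^*M$ and $\kappa'=1-MM^*$. Along the flow $M$ is normal, and
$$\kappa=\kappa'=(1-\theta)T+\theta(1-a^*a)+\theta(1-\theta)b^*b .\tag{14}$$
Define $r$ by $1/r=\operatorname{tr}\kappa_x=T-\theta^2\tau$. Then $\kappa\asymp1/r\asymp1-\theta+\eta$ and $r'=2\theta\tau r^2$. Also $\int r\,d\theta\lesssim\ell$, and $\int^\theta r^{j+1}\lesssim r^j$ for $j=1,2$.

For any block diagonal strict contraction $M$, unitarity of $V$ gives the Ward identities
$$\Gamma^*\kappa\Gamma=1+M\Gamma+\Gamma^*M^*,\qquad\Gamma\kappa'\Gamma^*=1+\Gamma M+M^*\Gamma^*.\tag{15}$$
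Since $M\kappa=\kappa'M$, the kernel $J_{xy}=\operatorname{tr}\kappa_x\Gamma_{xy}\kappa'_y\Gamma_{xy}^*$ has equal row and column sums,
$$\sum_yJ_{xy}=\sum_yJ_{yx}=\operatorname{tr}\kappa_x+2\operatorname{Re}\operatorname{tr}M_x\kappa_x\Gamma_{xx}.\tag{16}$$
Its Laplacian $D=\Delta_J$ and the transpose $D^{\mathsf T}$ thus both annihilate constants. For real $\varphi$ we write
$$D(\varphi)=\langle\varphi,D\varphi\rangle=\tfrac12\sum_{x,y}J_{xy}(\varphi_x-\varphi_y)^2 .$$

On functions of mean zero we compare $D^{-1}$ with the Fourier multiplier
$$S=\frac1{T^2\gamma(q)}+r-\frac1T .$$
A direct calculation gives
$$\frac{r^2}S=r-\hat\Theta,\qquad\hat\Theta:=\frac{\hat K}{1-\theta^2\tau\hat K},\qquad1-\theta^2\tau\hat K=\frac1{rT}+\theta^2\tau\gamma .$$
In particular $|\hat\Theta|\le\hat\Theta(0)=r$ and $|\hat\Theta|\lesssim(r^{-1}+|q|^2)^{-1}$. Let $\mathcal C$ be the inverse of the nearest-neighbour Laplacian on functions of mean zero. Since $d\ge2$ and $r\lesssim N$,
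$$\frac r2\le S\le r+C\mathcal C,\qquad\mathcal C_{xx}\lesssim\ell,\qquad\max_{x,y}|\Theta_{xy}|\lesssim\ell .\tag{17}$$

At $\theta=0$ one would have $D=S^{-1}$ exactly. At $\theta=1$, (9) and (14) give $J_{xy}=4\eta^2P_{xy}$ for $x\ne y$. Put $\Phi=\operatorname{tr}|h|^{-2}$. Then
$$\Pi=|G|^2+4\alpha^2|G|^4\hat K,\qquad\tau=4\alpha^2(\Phi-|G|^2),\qquad\nu=|G|^{-2}-\Phi^{-1}.$$
At $\theta=1$ these yield $\hat P_c=\Phi+4\alpha^2\Phi^2\hat\Theta$, and there $1/r=4\alpha\eta\Phi$. Hence
$$D=4\eta^2\Delta_P,\qquad S^{-1}=4\eta^2\Delta_c\qquad(\theta=1).\tag{18}$$

We now stop the flow. Let $\delta$ be the maximum of $|\operatorname{tr}m\Gamma_{ss}|$ over all sites $s$ and all monomials $m$ in $b_s,b_s^*$ of degree at most three. Let $\delta_0$ be the same maximum over $m\in\{1,b_s\}$. Let $\theta_1\le1$ be the first time at which one of
$$\max_{x,y}\|\Gamma_{xy}\|<\lambda,\qquad\delta_0<\lambda^{-3},\qquad\|S^{1/2}DS^{1/2}-1\|<\tfrac12\tag{19}$$
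fails, with $\theta_1=1$ if none does. They hold initially, since $\Gamma=\Gamma_0+O(\theta_0)$. Write $\Gamma^\varphi=[\varphi,\Gamma]$. Up to time $\theta_1$, (14) and (15) give
$$\|\Gamma\|\lesssim r,\qquad\|\Gamma\pi_x\|^2\lesssim\lambda r,\qquad|\Gamma\pi_x|_2^2\lesssim r,\qquad D(\varphi)\asymp r^{-2}|\Gamma^\varphi|_2^2\asymp\langle\varphi,S^{-1}\varphi\rangle,\tag{20}$$
the last for $\varphi$ of mean zero. We shall improve all three conditions in (19).

The first improvement comes from the Haar invariance at a single site. We claim that with high probability, for all $\theta\le\theta_1$,
$$\delta_0\lesssim\lambda^5/n,\qquad\delta\lesssim\lambda^6/n,\tag{21}$$
$$\operatorname{tr}mX=(\operatorname{tr}m+O(\varepsilon))\operatorname{tr}X+O((nN)^{-20}).\tag{22}$$
In (22), $m$ is a monomial in $b_s,b_s^*$ of degree at most two, and $X$ is $\Gamma_{sy}\kappa_y\Gamma_{sy}^*$ or $\Gamma_{ys}^*\kappa_y\Gamma_{ys}$ with $y\ne s$.

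Fix $\theta$ and $s$, and condition on all $U_x$ with $x\ne s$. Let $\partial_Y$ be the invariant derivative on $U(n)$, complex linear in $Y$, with $\partial_Yb_s=[Y,b_s]$. For a matrix function $Q(U_s)$ put $\operatorname{div}Q=n^{-2}\sum_{ij}(\partial_{E_{ij}}Q)_{ij}$, where $E_{ij}$ are the matrix units. A term $Q_1YQ_2$ in $\partial_YQ$ contributes $\operatorname{tr}Q_1\operatorname{tr}Q_2$ to it. For scalar $F$, invariance gives
$$\mathbb E\,F\operatorname{div}Q=-n^{-2}\,\mathbb E\,\partial_QF .$$

Let $\chi$ be a Lipschitz cutoff in $\|\Gamma_{ss}\|/\lambda$, equal to $1$ below $2$ and to $0$ above $3$. Since $\partial_Y\Gamma_{sx}=\theta\Gamma_{ss}[Y,b]\Gamma_{sx}$, we have $|\partial_Y\chi|\lesssim\lambda\|Y\|$. Suppose that $\|Q\|\le q_1$ and $|\partial_Y\operatorname{div}Q|\le q_2\|Y\|$ on the support of $\chi$. Take $F=\chi^{2p}\,\overline{\operatorname{div}Q}\,|\operatorname{div}Q|^{2p-2}$. Hölder's inequality gives
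$$\|\chi\operatorname{div}Q\|_{L^{2p}}\lesssim\frac{\sqrt{p\,q_1q_2}}n+\frac{p\lambda q_1}{n^2}.\tag{23}$$
With $p\asymp\ell$, this bound holds for $|\chi\operatorname{div}Q|$ itself with high probability.

Let $\Gamma^\circ$ be $\Gamma$ with $M_s$ replaced by $a_0$. It does not depend on $U_s$. By (15), $T\|\Gamma^\circ_{ss}\|^2\le1+2\|\Gamma^\circ_{ss}\|$, so $\|\Gamma^\circ_{ss}\|\lesssim1$. The resolvent identity gives
$$\Gamma_{sx}=Z\Gamma^\circ_{sx},\qquad Z=1+\theta\Gamma_{ss}b=(1-\theta\Gamma^\circ_{ss}b)^{-1}.$$
On the support of $\chi$ we thus have $\|Z\|\lesssim\lambda$ and $\|Z^{-1}\|\lesssim1$.

Take first $Q=m\Gamma_{sx}/\|\Gamma^\circ_{sx}\|$, for which $q_1\lesssim\lambda$ and $q_2\lesssim\lambda^3$. (If a normalizing factor vanishes, there is nothing to prove.) Put $g_{sx}=\operatorname{tr}\Gamma_{sx}$ and $g'_{sx}=\operatorname{tr}b_s\Gamma_{sx}$. Computing the divergence, we find that wherever $\max\|\Gamma_{xy}\|\le2\lambda$,
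$$\operatorname{tr}m\Gamma_{sx}=(\operatorname{tr}m)g_{sx}-\theta(\operatorname{tr}m\Gamma_{ss})g'_{sx}+\theta(\operatorname{tr}bm\Gamma_{ss})g_{sx}+O(\varepsilon_1).\tag{24}$$

Take next $Q=mX/\operatorname{tr}X^\circ$, where $X=\Gamma_{sy}\kappa_y\Gamma_{sy}^*=ZX^\circ Z^*$. Here $X^\circ\ge0$ does not depend on $U_s$, and $\operatorname{tr}X^\circ\lesssim\operatorname{tr}X$. Since $\|X^\circ\|\le n\operatorname{tr}X^\circ$, we have $q_1\lesssim\lambda^2n$ and $q_2\lesssim\lambda^4$. Moreover
$$\partial_YX=\theta\Gamma_{ss}[Y,b]X+\theta X[Y,b^*]\Gamma_{ss}^*,$$
so $\operatorname{div}(mX)=\operatorname{tr}mX-\operatorname{tr}m\operatorname{tr}X+O(\delta\operatorname{tr}X)$. Thus (23) gives (22) with $\varepsilon+\delta$ in place of $\varepsilon$.

We apply these two estimates on a time grid of spacing $(nN)^{-200}$. All quantities are Lipschitz in $(\theta,U)$ with constants that are fixed powers of $N$. The modulus of continuity of Brownian motion extends the estimates to all $\theta\le\theta_1$, at the price of the additive error in (22). That error is harmless below, because $S\lesssim N$, and we drop it.

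To prove (21), set $x=s$ in (24). This gives $\delta\lesssim\lambda\delta_0+\varepsilon_1$. Inserting this bound in the case $m=b^2$ gives
$$\operatorname{tr}b^2\Gamma_{ss}=\tau'g_{ss}+O(\lambda\delta_0^2+\varepsilon_1).$$
With $e=\lambda^2\delta_0^2+\lambda\varepsilon_1$, the case $m=b$ now reads $g'_{sx}=\theta\tau'g_{ss}g_{sx}+O(e)$. The resolvent identity $g=\Gamma_0+\theta\Gamma_0g'$ shows that the entries of $g-\Gamma_0$ are $O(\lambda\delta_0+e)$. Therefore
$$g'_{sx}=\theta\tau'g_{ss}\Gamma_0(s,x)+O(e),\qquad g_{xx}=\theta^2\tau'\sum_sK'_{xs}g_{ss}+O(e).$$
By (10) and $\Gamma_0(s,s)=0$ we get $\delta_0\lesssim e$. As $\delta_0\le\lambda^{-3}$, this means $\delta_0\lesssim\lambda\varepsilon_1$. This proves (21), and then (22), since $\delta\lesssim\varepsilon$.

By (14), $r\kappa_s$ is a combination of monomials of degree at most two with bounded coefficients. So the sums (16) equal $r^{-1}(1+O(\delta))$. Likewise, (12) and (22) give, for $x,y\ne s$,
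$$B_s(\Gamma_{xs}^*\kappa_x\Gamma_{xs},\Gamma_{sy}\kappa_y\Gamma_{sy}^*)=(2\theta\tau+O(\varepsilon))\,r^2J_{xs}J_{sy}.\tag{25}$$

We come to the evolution of $D$, which is the main step. For real $\varphi,\psi$, (16) gives
$$\langle\varphi,D\psi\rangle=\operatorname{tr}\varphi\psi\kappa+2\operatorname{Re}\operatorname{tr}\varphi\psi M\kappa\Gamma-\operatorname{tr}\kappa\varphi\Gamma\kappa'\psi\Gamma^* .$$
This is a smooth function of the blocks $M_s$. For every $M$ it is unchanged when constants are added to $\varphi$ and $\psi$. In the term of Itô's formula that belongs to the site $s$, we may therefore replace $\varphi,\psi$ by $\tilde\varphi=\varphi-\varphi_s$ and $\tilde\psi=\psi-\psi_s$. After this shift, $M_s$ enters only through $\Gamma$. Using $\pi_s\Gamma\tilde\psi=-\pi_s\Gamma^\psi$ and $\tilde\varphi\Gamma\pi_s=\Gamma^\varphi\pi_s$, we obtain the exact equation
$$d\langle\varphi,D\psi\rangle=2\operatorname{Re}\sum_s\operatorname{tr}\big[(dM_s+\mathcal I_s\,d\theta)(\Gamma^\psi\Xi\,\Gamma^\varphi)_{ss}\big]-\sum_sB_s\big((\Gamma^*\kappa\tilde\varphi\Gamma)_{ss},(\Gamma\kappa\tilde\psi\Gamma^*)_{ss}\big)\,d\theta .\tag{26}$$
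Here $\Xi=\kappa\Gamma^*\kappa-\kappa M$, and $\|\Xi\|\lesssim1/r$. Every term in (26) contains a difference of $\varphi$ and a difference of $\psi$.

By (20), the term with $\mathcal I$ is $O(\delta r)\sqrt{D(\varphi)D(\psi)}$. By (25), the last sum in (26) equals $r'\langle\varphi,D^2\psi\rangle$ up to an error of order
$$\varepsilon r^2\sum_s\Big(\sum_xJ_{xs}|\varphi_x-\varphi_s|\Big)\Big(\sum_yJ_{sy}|\psi_y-\psi_s|\Big)\lesssim\varepsilon r\sqrt{D(\varphi)D(\psi)},$$
where we used the Cauchy–Schwarz inequality and (16). Writing $d\mathcal N$ for the martingale part, we have
$$dD=(-r'D^2+\mathcal E)\,d\theta+d\mathcal N,\qquad\|S^{1/2}\mathcal ES^{1/2}\|\lesssim\varepsilon r .\tag{27}$$

We claim that the martingale part obeys
$$\langle d\mathcal N\psi,S\,d\mathcal N\psi\rangle\lesssim\varepsilon^2rD(\psi)\,d\theta,\tag{28}$$
and that the same holds for its transpose. By (17) it suffices to replace $S$ by $\mathcal C$ and by $r$.

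Write $\mathcal C=\sum_j\varphi_j\varphi_j^{\mathsf T}$ with real $\varphi_j$. Then
$$\sum_j|\Gamma^{\varphi_j}\pi_s|_2^2\le4\max_x\mathcal C_{xx}\,|\Gamma\pi_s|_2^2\lesssim\ell r .$$
Since $\|X\|^2\le n|X|_2^2$, the contribution of $\mathcal C$ to the rate in (28) is at most a constant times
$$n^{-1}\|\Xi\|^2\sum_s|\pi_s\Gamma^\psi|_2^2\sum_j|\Gamma^{\varphi_j}\pi_s|_2^2\lesssim n^{-1}\ell\,rD(\psi).$$

For the contribution of $r$, let $\varphi$ run through the indicators of the sites $x$. By (15), $\Xi\Gamma=\kappa(1+\Gamma^*M^*)$. As $\Gamma^\psi$ has zero diagonal blocks,
$$(\Gamma^\psi\Xi\,\Gamma^\varphi)_{ss}=(\Gamma^\psi\Xi)_{sx}\Gamma_{xs}-\delta_{xs}Y_sM_s^*,\qquad Y_s=(\Gamma^\psi\kappa\Gamma^*)_{ss}=Y_s^* .$$
Summed over $x$, the first term contributes a rate $\lesssim n^{-2}\lambda^2|\Gamma^\psi\Xi|_2^2\lesssim n^{-2}\lambda^2D(\psi)$. In the second term there is a cancellation:
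$$2\operatorname{Re}\operatorname{tr}dM_sY_sM_s^*=-i\theta^{-1/2}\operatorname{tr}[dW_s,\kappa_s]Y_s .$$
By (14), $\kappa_s$ differs from a scalar by $O(\theta/r)$, and by (20), $|Y_s|_2^2\lesssim\lambda r^{-1}|\pi_s\Gamma^\psi|_2^2$. This term therefore contributes a rate $\lesssim n^{-2}\lambda D(\psi)/r$. Multiplying both rates by $r$ proves (28). The transposed bound follows by taking adjoints.

Now let $R=D^{-1}$ on functions of mean zero. The main term of (27) gives $dR=r'd\theta=dS$. Put $\tilde R=S^{-1/2}RS^{-1/2}$, $\tilde{\mathcal E}=S^{1/2}\mathcal ES^{1/2}$ and $d\tilde{\mathcal N}=S^{1/2}d\mathcal NS^{1/2}$. Itô's formula yields
$$d(R-S)=S^{1/2}\big(-\tilde R\tilde{\mathcal E}\tilde R\,d\theta-\tilde R\,d\tilde{\mathcal N}\tilde R+\tilde R\,d\tilde{\mathcal N}\tilde R\,d\tilde{\mathcal N}\tilde R\big)S^{1/2}.$$
Here $\|\tilde R\|\le2$. By (28), $d\tilde{\mathcal N}^{\mathsf T}d\tilde{\mathcal N}$ and $d\tilde{\mathcal N}d\tilde{\mathcal N}^{\mathsf T}$ are $O(\varepsilon^2r)\,d\theta$. By the Cauchy–Schwarz inequality, so is the last term in the bracket.

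Fix a time $\theta_*$, multiply from both sides by $S(\theta_*)^{-1/2}$, and integrate up to a time $\theta\le\min(\theta_*,\theta_1)$. The operators $S(\theta)$ commute and increase. Hence the drift contributes $O(\varepsilon\ell)$, and both quadratic variations are $O(\varepsilon^2\ell)$. By (13), the martingale is $O(\varepsilon\ell)$ with high probability. The initial value is $O(N^3\theta_0)$.

Choose $O(\ell)$ times $\theta_*$ between which $r$ at most doubles. Since $S\ge r/2$, every $\theta$ has a $\theta_*\ge\theta$ with $S(\theta_*)\le3S(\theta)$. Thus with high probability
$$\|S^{1/2}DS^{1/2}-1\|\lesssim\varepsilon\ell\qquad(\theta\le\theta_1).\tag{29}$$

It remains to bound the blocks of $\Gamma$. We first show that each column is spread out. Fix $y$ and put $w_x=|\Gamma_{xy}|_2^2$. Then $\sum_xw_x\lesssim r$ and $w_x\le\lambda^2$, so $\|w\|^2:=\sum_xw_x^2\lesssim\lambda^2r$. By (11),
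$$dw_x=2\operatorname{Re}\operatorname{tr}\Gamma_{xy}^*\big(\Gamma(dM+\mathcal I\,d\theta)\Gamma\big)_{xy}+\sum_sB_s(\Gamma_{xs}^*\Gamma_{xs},\Gamma_{sy}\Gamma_{sy}^*)\,d\theta .$$
The terms $B_s$ contribute $O(r^2\langle w,Jw\rangle)$ to the drift of $\|w\|^2$. By (16), (29) and (17),
$$r^2\langle w,Jw\rangle=r(1+O(\delta))\|w\|^2-r^2D(w)\le\langle w,\Theta w\rangle+C\varepsilon\ell\,r\|w\|^2\lesssim\ell r^2 .$$
The term with $\mathcal I$ contributes $\lesssim\lambda^2|\Gamma\pi_y|_2\,|\Gamma\mathcal I\Gamma\pi_y|_2\lesssim\lambda^2\delta r^2$. The Itô correction is
$$\lesssim n^{-2}\sum_{x,s}|\Gamma_{sy}\Gamma_{xy}^*\Gamma_{xs}|_2^2\lesssim n^{-2}\lambda^3r^2 .$$
The quadratic variation of $\|w\|^2$ grows at a rate
$$\lesssim n^{-2}\sum_s|\Gamma_{sy}(\Gamma^*w\Gamma)_{ys}|_2^2\lesssim n^{-2}\lambda^6r^3 .$$
We integrate and apply (13) at the times $\theta_*$. With high probability, for all columns and all rows,
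$$\|w\|^2\lesssim\ell r\qquad(\theta\le\theta_1).\tag{30}$$

Finally, let $Y$ be the martingale part of $\Gamma_{xy}$. Splitting the sum according to whether $w_s\le t$ or $w_s>t$, and using (20) and (30), we get
$$\frac{dY\,dY^*}{d\theta}\lesssim\sum_sw_s\Gamma_{xs}\Gamma_{xs}^*\lesssim t\lambda r+\frac{\lambda^2\ell r}t .$$
The choice $t=\sqrt{\lambda\ell}$ gives $\lambda^{3/2}\ell^{1/2}r$. The same bound holds for $dY^*dY$. By (13), $\|Y\|\lesssim\lambda^{3/4}\ell^{5/4}=\ell^{23/4}$ with high probability. The drift of $\Gamma_{xy}$ has norm $\lesssim\delta\lambda r$ and integrates to $O(1)$. Hence
$$\max_{x,y}\|\Gamma_{xy}\|\lesssim\ell^{23/4}\qquad(\theta\le\theta_1).\tag{31}$$

For large $n_0$, the bounds (21), (29) and (31) are strictly stronger than (19). By continuity of the paths, $\theta_1=1$ with high probability. At $\theta=1$, (9) gives $\operatorname{tr}\mathbf G_{xx}-G=-2i\alpha\operatorname{tr}h_x^{-2}\Gamma_{xx}=O(\delta)$ and $\|\mathbf G_{xy}\|\lesssim\lambda$. This proves (5). Equations (18) and (29) prove (6). ∎

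The exponents of $\ell$ have not been optimized. The theorem does not cover the band edges, the case $d=1$, or the limit $\eta\to0$ at fixed $n$. For $d=2$ some upper bound on the volume is expected to be necessary, because of localization. For $d\ge3$ one expects diffusion at all times for fixed large $n$. A proof would have to treat the rare regions that our union bounds exclude, as is done for the Anderson model in [9].

---

[1] P. Soven, Phys. Rev. **156**, 809 (1967); B. Velický, Phys. Rev. **184**, 614 (1969).

[2] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[3] F. Wegner, Phys. Rev. B **19**, 783 (1979).

[4] A. M. Khorunzhy and L. A. Pastur, Commun. Math. Phys. **153**, 605 (1993).

[5] P. Neu and R. Speicher, arXiv:cond-mat/9410063; arXiv:cond-mat/9410064.

[6] F. Yang and J. Yin, arXiv:2501.08608; S. K. Truong, F. Yang, and J. Yin, arXiv:2503.11382; S. Dubova, F. Yang, H.-T. Yau, and J. Yin, arXiv:2507.20274.

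[7] H. Fu, arXiv:2611.00598.

[8] X. Lai and F. Yang, arXiv:2609.24426.

[9] OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint (2026), github.com/openai/math.

[10] F. Yang and J. Yin, arXiv:2612.36895.

[11] Z. Bao, L. Erdős, and K. Schnelli, arXiv:1508.05905; arXiv:1509.07080.

[12] P. von Soosten and S. Warzel, Lett. Math. Phys. **109**, 905 (2019); S. Dubova and K. Yang, arXiv:2412.15207; H.-T. Yau and J. Yin, arXiv:2501.01718.

[13] Z. Che and B. Landon, arXiv:1701.00513.

[14] L. Pastur and V. Vasilchuk, Commun. Math. Phys. **214**, 249 (2000).

[15] P. Biane, Math. Z. **227**, 143 (1998); S. T. Belinschi and H. Bercovici, J. Anal. Math. **101**, 357 (2007).

[16] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).

[17] E. Bacry, S. Gaïffas, and J.-F. Muzy, arXiv:1412.7705; T. Maître, arXiv:2505.07389.
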